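# Sharpness of the directed polymer phase transition on all transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the directed polymer in an i.i.d. environment, let $\beta_c$ be the threshold for strong disorder and $\bar\beta_c$ the threshold for a negative free energy. We prove that $\beta_c=\bar\beta_c$ for simple random walk on every locally finite vertex-transitive graph. For an arbitrary random walk on an arbitrary countable group we prove a dichotomy. If the step distribution $p$ satisfies $\sum_x p(x)^s<\infty$ for some $s<1$, then $\beta_c=\bar\beta_c$. Otherwise $\bar\beta_c=\infty$. The proof shows that the size-biased entropy criterion used by Viveros becomes exact when it is applied to blocks of steps. It uses no bound on volume growth.

## 1. Introduction

### 1.1 The model

Let $P$ be a Markov kernel on a countable set $V$ with a base point $o$. Except in Proposition 3, we assume:

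- $P$ is *transitive*: the permutations of $V$ that preserve $P$ act transitively.
- $P$ is *doubly stochastic*: $\sum_xP(x,y)=1$ for every $y$.

Both hold for simple random walk on a locally finite transitive graph. Both also hold for every random walk $P(x,y)=p(x^{-1}y)$ on a countable group. Write $\mathbf P,\mathbf E$ for the chain $(S_k)$ started at $o$, and put $p_n(x)=P^n(o,x)$.

Let $(\omega_{k,x})_{k\ge1,x\in V}$ be i.i.d. and nonconstant, with law $\mathbb P$. Assume that $\lambda(\beta)=\log\mathbb E e^{\beta\omega}$ is finite for all real $\beta$. For $\beta\ge0$ put
$$\xi_{k,x}=e^{\beta\omega_{k,x}-\lambda(\beta)},\qquad W_n(x)=\mathbf E\Big[\prod_{k=1}^n\xi_{k,S_k};\,S_n=x\Big],\qquad W_n=\sum_xW_n(x).$$
The martingale $W_n$ has an almost sure limit $W_\infty$. By Jensen's inequality $\mathbb E\log W_n$ is superadditive, so the free energy $F(\beta)=\lim n^{-1}\mathbb E\log W_n\le0$ exists. Define
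$$\beta_c=\sup\{\beta:W_\infty>0\text{ a.s.}\},\qquad \bar\beta_c=\sup\{\beta:F(\beta)=0\}.$$
The transition is *sharp* if $\beta_c=\bar\beta_c$.

### 1.2 Previous results

Sharpness on $\mathbb Z^d$ was conjectured by Carmona–Hu [4] and Comets–Yoshida [7]. It was proved for $d=1$ in [6] and for $d=2$ in [14]. Junk and Lacoin proved it in all dimensions [11]. They then extended it to all environments as above and all walks on $\mathbb Z^d$ with a finite moment of some positive order [12]. Sharpness is also known in two exactly recursive settings: the directed tree [13] and hierarchical lattices [15].

Cosco, Seroussi and Zeitouni [8] began the systematic study of general graphs. They proved $\bar\beta_c=0$ on a class of graphs of spectral dimension below two, and they found Galton–Watson examples with $\beta_c<\bar\beta_c$. Sharpness also fails on supercritical percolation clusters [9] and for certain correlated environments [2].

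Viveros [16] showed that sharpness can fail on $\mathbb Z$ itself. If $p(x)=L(|x|)/|x|$ with $L$ slowly varying, then $\bar\beta_c=\infty$. Yet a size-biasing argument gives $W_\infty=0$ as soon as
$$\beta\lambda'(\beta)-\lambda(\beta)>-\sum_xp(x)\log p(x).\tag{1.1}$$

To our knowledge, sharpness on general transitive graphs has remained open. The proof in [11, 12] takes a union bound over a space-time box of polynomial volume, so it does not extend to graphs of superpolynomial growth.

### 1.3 Results

Consider the condition
$$\sum_yP(o,y)^s<\infty\quad\text{for some }s\in(0,1).\tag{R}$$
It is automatic when $P(o,\cdot)$ has finite support. Under (R), define
$$a_n(\beta)=\mathbb E\sum_xW_n(x)\log W_n(x),\qquad \beta_*=\inf\{\beta\ge0:\ a_n(\beta)>0\text{ for some }n\},$$
with $\inf\emptyset=\infty$. The inequality $a_1>0$ is exactly (1.1).

**Theorem 1.** *Assume (R).*

1. *If $\beta<\beta_*$, then $\sup_n\mathbb E[W_n\log W_n]<\infty$, $W_\infty>0$ almost surely, and $F(\beta)=0$.*
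2. *If $\beta>\beta_*$, then $F(\beta)<0$ and $W_n\to0$ exponentially fast almost surely.*

*Hence $\beta_c=\bar\beta_c=\beta_*$. In particular, the transition is sharp for simple random walk on every locally finite transitive graph.*

**Theorem 2.** *If (R) fails, then $F(\beta)=0$ for every $\beta\ge0$.*

So on any group the two critical points can differ only as they do in Viveros' example, with $\bar\beta_c=\infty$.

The dichotomy is new even on $\mathbb Z$. A finite moment implies (R), by Hölder's inequality. But the walk with $p(\pm2^{k^2})\propto2^{-k}$ satisfies (R) and has no finite moment of positive order.

No uniform statement is possible at $\beta_c$ itself. There $W_\infty>0$ on $\mathbb Z^3$ [11], whereas $W_\infty=0$ on the directed tree [13], which is the walk on a free group with steps among the positive generators.

Double stochasticity cannot be dropped.

**Proposition 3.** *For Gaussian $\omega$, there is a transitive nearest-neighbour Markov kernel on a regular tree with $\beta_c<\bar\beta_c$.*

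### 1.4 Method

We take two ideas from [16]. The first is to compare, under the size-biased law, the energy collected along the distinguished path (the *spine*) with the entropy cost of following it. The second is to decompose other paths according to their contacts with the spine. The spine construction for polymers goes back to Birkner [1].

Let $f_n=\mathbb E[W_n\log W_n]$. For Gaussian disorder on $\mathbb Z^d$, the growth of $f_n$ was related to the free energy by Hu and Shao [10]. Let $N_n$ be the mean number of contacts between the spine and a polymer path, and let $H_n$ be the Shannon entropy of $S_n$. We have $\partial_\beta f_n\ge cN_n$, and below $\beta_*$ we have $f_n\le H_n$. The two main estimates, valid below $\beta_*$, are the following.

- **(A)** If $f_n$ is large, then $N_n\ge cf_n\log f_n$. The entropy criterion, applied at stopping times, forces the endpoint distribution to lose track of the spine often and at every scale. Each recovery requires contacts.
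- **(B)** There is $m$ with $H_m\le C(1+N_n)$ and $f_n\le2f_m+C$. A path with few contacts makes its last contact early.

Integrating (A) gives $f_m\le C+H_m^\kappa$ with $\kappa<1$. Then (B) gives $\partial_\beta f_n\ge cf_n^{1/\kappa}$ whenever $f_n$ is large. This would make $f_n$ blow up unless it is bounded uniformly in $n$.

## 2. Preliminaries

Sections 2–5 assume (R). Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $P$, the law of $\omega$, and the compact ranges of $\beta>0$ under consideration.

Put $\chi=\mathbb E\xi^2$, which is strictly increasing in $\beta\ge0$. Since $P$ is doubly stochastic, both $P$ and its transpose are contractions of $\ell^2(V)$ and of $\ell^\infty(V)$.

If $W$ is the partition function of any probability law on paths of length $n$, Jensen's inequality gives
$$\|(\log W)_-\|_{L^2(\mathbb P)}\le n\|\log\xi\|_{L^2(\mathbb P)}.\tag{2.1}$$

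### 2.1 The spine

Let $M_{k-1,k}(x,y)=P(x,y)\xi_{k,y}$ and $M_{k,l}=M_{k,k+1}\cdots M_{l-1,l}$, with $M_{k,k}=\mathrm{Id}$. Then $W_n(x)=M_{0,n}(o,x)$.

Define a law $Q$ on pairs $(S,\omega)$ as follows. The spine $S$ has law $\mathbf P$. Given $S$, the variables $\omega_{k,x}$ are independent. Their law is tilted by the density $\xi$ if $x=S_k$, and is unchanged otherwise. We write $Q[\cdot]$ for expectation. Let
$$\mathcal Y_n=\sigma(\omega_{k,x}:k\le n,\ x\in V),\qquad \mathcal F_n=\mathcal Y_n\vee\sigma(S_0,\dots,S_n).$$
For $\mathcal F_n$-measurable $g\ge0$,
$$Q[g]=\mathbb E\,\mathbf E\Big[g\prod_{k\le n}\xi_{k,S_k}\Big].\tag{2.2}$$
Thus $Q$ has density $W_n$ on $\mathcal Y_n$. Given $\mathcal Y_n$, the path $(S_k)_{k\le n}$ has the polymer law $W_n^{-1}\prod_{k\le n}\xi_{k,S_k}\,d\mathbf P$.

Given $\mathcal F_k$, the future is a copy of the same construction started from $(k,S_k)$. This Markov property also holds at stopping times. By transitivity, we may identify the copy with the original.

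Set
$$Z_{k,l}=M_{k,l}(S_k,S_l),\qquad Z_n=Z_{0,n},\qquad \mu_n(x)=\frac{W_n(x)}{W_n},\qquad h_n=-\log\mu_n(S_n)=\log\frac{W_n}{Z_n}.$$
Then $h_n\ge0$, and $Z_{j,l}\ge Z_{j,k}Z_{k,l}$ for $j\le k\le l$. Moreover $f_n=Q[\log W_n]$ and $a_n=Q[\log Z_n]$.

The number $Q[h_n]$ is the conditional entropy of $S_n$ given $\mathcal Y_n$. It is therefore at most $H_n$, and $H_n\le nH_1<\infty$ by (R). Hence
$$a_n\le0\quad\Longrightarrow\quad f_n\le H_n.\tag{2.3}$$

For a fixed horizon $n$, we enlarge $Q$ by a path $S'$ that has the polymer law conditionally on $\mathcal F_n$. A *contact* is a time $k\le n$ with $S'_k=S_k$. List the contacts as $0=k_0<k_1<\dots<k_L$, and put $N_n=Q[L]$.

**Lemma 4.** *Both $f_n$ and $a_n$ are nondecreasing in $\beta$, and $\partial_\beta f_n\ge cN_n$.*

*Proof.* Let $W$ be the partition function of any probability law on paths of length $n$. For a space-time site $z$, write $W=A_z+B_z\xi_z$, where $A_z,B_z\ge0$ are independent of $\omega_z$.

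The suprema of $W$, $|\partial_\beta W|$ and $|\log W|$ over a compact range of $\beta$ have all moments. So we may differentiate under the expectation:
$$\partial_\beta\mathbb E[W\log W]=\sum_z\mathbb E\big[B_z\xi_z(\omega_z-\lambda')(1+\log W)\big]=\sum_z\mathbb E\big[B_z\operatorname{Cov}\big(\omega,\log(A_z+B_z\xi)\big)\big].$$
The covariance is taken in a single variable $\omega$ with the tilted law, whose mean is $\lambda'(\beta)$. In terms of two independent tilted variables $\omega,\omega'$, it is half the mean of
$$(\omega-\omega')\log\frac{A_z+B_z\xi}{A_z+B_z\xi'}\ \ge0.$$
With probability at least $c$, both variables lie in a fixed compact set and $\omega-\omega'\ge c$. On that event the displayed quantity is at least $cB_z/(A_z+B_z)$. Therefore
$$\partial_\beta\mathbb E[W\log W]\ge c\sum_z\mathbb E\frac{B_z^2}{A_z+B_z}\ge c\sum_z\mathbb E\frac{(B_z\xi_z)^2}{W}.$$
The last step uses $W\ge(A_z+B_z)\min(1,\xi_z)$.

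For $W=W_n$ the last sum is $N_n$. For $a_n$, apply the inequality to the bridge partition functions $W^x=W_n(x)/p_n(x)$, and use $a_n=\sum_xp_n(x)\mathbb E[W^x\log W^x]-H_n$. ∎

### 2.2 The endpoint overlap

For a nonnegative vector $w\neq0$, let $\Psi(w)=\|w\|_2^2/\|w\|_1$. This function is convex and homogeneous of degree one. Put
$$\theta_k=\mathbb E\,\Psi(W_k(\cdot))=Q\big[\|\mu_k\|_2^2\big]=Q[e^{-h_k}].$$
Decomposing over the first step and using convexity gives $\theta_{k+1}\le\theta_k$. Averaging over the first $k$ layers of the environment and using Jensen's inequality then gives
$$\theta_k\ge\theta_{k+R}\ge\mathbb E\,\Psi(p_kM_{0,R}).\tag{2.4}$$

The next lemma is a size-biased form of the standard overlap estimates of [3, 5].

**Lemma 5.** *Let $\log W_k=\Gamma_k+X_k$ be the Doob decomposition under $Q$ in the filtration $(\mathcal Y_k)$, where $X$ is the martingale part. Then $\Gamma$ is nondecreasing, and*
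$$Q[\Gamma_n]=f_n,\qquad Q[\Gamma_n^2]\le2f_n^2,\qquad Q[X_n^2]\le Cf_n,\qquad \sum_{k=1}^n\theta_k\le Cf_n.$$

*Proof.* For a probability vector $\nu$, let $U=\sum_x\nu(x)\xi_{1,x}$. Then $\mathbb E(U-1)^2=(\chi-1)\|\nu\|_2^2$ and $\mathbb E[(U-1)^2(U+1)]\le C\|\nu\|_2^2$. Since $u\log u-u+1\ge(u-1)^2/(2u+2)$, Cauchy–Schwarz gives
$$\mathbb E[U\log U]\ge c\|\nu\|_2^2.$$
Next, $u\log^2u\le(u-1)^2$ and $1/U\le\sum_y\nu(y)/\xi_{1,y}$. These give
$$\mathbb E[U\log^2U]\le C\|\nu\|_2^2,\qquad \mathbb E\Big[U^{-1}\sum_x\nu(x)^2\xi_{1,x}^2\Big]\le C\|\nu\|_2^2.$$
For $\nu=\mu_kP$, the three left-hand sides are respectively
$$\Gamma_{k+1}-\Gamma_k,\qquad Q[\log^2(W_{k+1}/W_k)\mid\mathcal Y_k],\qquad Q[\|\mu_{k+1}\|_2^2\mid\mathcal Y_k].$$
This proves every claim except the bound on $Q[\Gamma_n^2]$. It also shows that $f_n$ is nondecreasing in $n$.

Given $\mathcal Y_k$, the ratio $W_n/W_k$ is under $\mathbb P$ a convex combination of copies of $W_{n-k}$. Convexity of $u\log u$ gives $Q[\Gamma_n-\Gamma_k\mid\mathcal Y_k]\le f_{n-k}\le f_n$. Now take expectations in $\Gamma_n^2\le2\sum_{k<n}(\Gamma_{k+1}-\Gamma_k)(\Gamma_n-\Gamma_k)$. ∎

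### 2.3 The entropy of the walk

Let $v_{k,l}=-\log P^{l-k}(S_k,S_l)$ and $v_m^*=\max_{l\le m}v_{0,l}$. Then $v_{j,l}\le v_{j,k}+v_{k,l}$ and $\mathbf Ev_{0,m}=H_m$. Condition (R) says that $v_{0,1}$ has an exponential moment.

The following is a bound of Hoffmann-Jørgensen type.

**Lemma 6.** *For $m\ge1$ and $u\ge0$, we have $\mathbf P(v_m^*\le u)\,H_m\le u+C\log(m+1)$.*

*Proof.* Let $\eta=\mathbf P(v_m^*\le u)$, which we may assume positive. Set $\tau_0=0$ and
$$\tau_{i+1}=m\wedge\inf\{l>\tau_i:v_{\tau_i,l}>u\}.$$
Each piece reaches $m$ with conditional probability at least $\eta$. So the number $J$ of pieces has mean at most $1/\eta$. Each piece costs at most $u$ plus the cost of its last step. Hence for every $t\ge0$,
$$v_{0,m}\le J(u+t)+\sum_{k\le m}(v_{k-1,k}-t)_+.$$
Take $t=C\log(m+1)$, with $C$ so large that the last sum has mean at most $1$. ∎

## 3. Consequences of $\beta<\beta_*$

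In Sections 3 and 4 we fix $0<b_1<b_2<b_3<\beta_*$ and take $\beta\in[b_1,b_3]$. Thus $a_n\le0$ for all $n$.

Let $\ell_R$ be the number of collisions in $[1,R]$ of two independent walks $S^1,S^2$ started at $o$. Put
$$A_R=\mathbb E\|W_R(\cdot)\|_2^2=\mathbf E^{\otimes2}\big[\chi^{\ell_R};\,S^1_R=S^2_R\big].$$
In these two sections we also assume
$$A_{R_0}(b_1)\ge2\quad\text{for some }R_0.\tag{3.1}$$
Section 5 shows that this loses no generality. Since $A_R$ is supermultiplicative in $R$ and increasing in $\beta$, we have $A_{jR_0}\ge2^j$ on $[b_1,b_3]$.

### 3.1 The entropy criterion at stopping times

**Lemma 7.** *For bounded $(\mathcal F_k)$-stopping times $\sigma\le\rho$,*
$$Q[\log(W_\rho/W_\sigma)\mid\mathcal F_\sigma]\le1+Q[h_\rho\mid\mathcal F_\sigma].$$

*Proof.* We first show that $Q[\log Z_\tau]\le0$ for every stopping time $\tau$ with $1\le\tau\le b$. Iterate $\tau$, using the Markov property and transitivity. This produces times $0=\tau_0<\tau_1<\cdots$ for which the pairs $(\tau_i-\tau_{i-1},\log Z_{\tau_{i-1},\tau_i})$ are i.i.d.

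Let $J$ be the first index with $\tau_J\ge n$. Then $n/b\le J\le n$. Supermultiplicativity and Wald's identity give
$$0\ge a_{n+b}\ge Q[J]\,Q[\log Z_\tau]+\min_{0\le j\le b}a_j.$$
Letting $n\to\infty$ proves the claim. By the Markov property, it follows that
$$Q[\log Z_{\sigma,\rho}\mid\mathcal F_\sigma]\le0.\tag{3.2}$$

Now let $n$ bound $\rho$, and fix $k\le n$. For $k\le l\le n$ set
$$Y_l=\frac{Z_l}{W_kZ_{k,l}}=\frac{(\mu_kM_{k,l})(S_l)}{M_{k,l}(S_k,S_l)},\qquad \mathcal G_l=\mathcal F_k\vee\mathcal Y_n\vee\sigma(S_l,\dots,S_n).$$
For $l>k$, formula (2.2) gives
$$Q(S_{l-1}=y\mid\mathcal G_l)=\frac{M_{k,l-1}(S_k,y)\,M_{l-1,l}(y,S_l)}{M_{k,l}(S_k,S_l)}.$$
Hence $Q[Y_{l-1}\mid\mathcal G_l]\le Y_l$. So $Y_n,Y_{n-1},\dots,Y_k$ is a nonnegative supermartingale. Also
$$Q[Y_n\mid\mathcal F_k]\le\sum_x(\mu_kP^{n-k})(x)=1.$$
The maximal inequality gives $Q(\max_lY_l\ge e^t\mid\mathcal F_k)\le e^{-t}$. Thus $Q[\max_l\log Y_l\mid\mathcal F_k]\le1$.

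On $\{\sigma=k\}$ we have $\log(W_\rho/W_\sigma)=h_\rho+\log Y_\rho+\log Z_{\sigma,\rho}$. The lemma now follows from (3.2). ∎

### 3.2 Large atoms and heat kernel decay

That the overlap is carried by large atoms is an idea of Carmona and Hu [4]. We derive the version we need from a three-replica estimate.

**Lemma 8.** *There is $C_1\ge1$ with the following property. For every positive multiple $R$ of $R_0$ and every probability vector $\nu$, there is $B\subset V$ such that*
$$|B|\le e^{C_1R}\|\nu\|_2^2,\qquad \mathbb E\,\Psi(\nu M_{0,R})\ge\frac{A_R}2\sum_{x\notin B}\nu(x)^2.$$

*Proof.* Put $U=\|\nu M_{0,R}\|_1$ and $T_x=\|M_{0,R}(x,\cdot)\|_2^2$. Dropping the cross terms and using Cauchy–Schwarz, we get
$$\mathbb E\,\Psi(\nu M_{0,R})\ge\sum_x\nu(x)^2\,\mathbb E\frac{T_x}U\ge\sum_x\nu(x)^2\frac{A_R^2}{\mathbb E[T_xU]}.$$
Expand $\mathbb E[T_xU]$ over two walks started at $x$ and a third started from $\nu$. Triples in which the third walk meets neither of the others during $[1,R]$ contribute at most $A_R$. Every triple has mean weight at most $(\mathbb E\xi^3)^R$. Hence
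$$\mathbb E[T_xU]\le A_R+2(\mathbb E\xi^3)^Rg(x),\qquad g(x)=\sum_{j=1}^R\sum_yP^j(x,y)\,(\nu P^j)(y).$$
We have $\|g\|_2\le R\|\nu\|_2$. Take $B=\{x:2(\mathbb E\xi^3)^Rg(x)>1\}$, and bound $|B|$ by Chebyshev's inequality. Outside $B$ we have $\mathbb E[T_xU]\le2A_R$. ∎

**Lemma 9.** *For every $\varepsilon>0$ there is $K\ge1$ such that, for all $k$,*
$$Q\big[\|\mu_k\mathbf 1_{\{\mu_k<e^{-K}\}}\|_2^2\big]\le\varepsilon^2\theta_k.$$

*Proof.* Apply Lemma 8 to $\nu=\mu_k$. The $Q$-mean of $\mathbb E\Psi(\nu M_{0,R})|_{\nu=\mu_k}$ is $\theta_{k+R}\le\theta_k$. So the left-hand side is at most $(2/A_R+e^{C_1R-2K})\theta_k$. Choose $R$ large, and then $K$. ∎

**Lemma 10.** *There is $\delta>0$ such that $r_k:=\|p_k\|_2^2\le Ck^{-1-\delta}$ for all $k\ge1$.*

*Proof.* Put $\alpha=(\log2)/(C_1R_0)\in(0,1)$. We first claim that
$$\theta_k\ge c\,r_k^{1-\alpha}.\tag{3.3}$$
If $r_k\ge e^{-C_1R_0}$, this follows from $\theta_k\ge r_k$. Otherwise let $R$ be the largest multiple of $R_0$ with $e^{C_1R}r_k<1$. For $\nu=p_k$, the set $B$ in Lemma 8 is then empty, and $A_R\ge\frac12r_k^{-\alpha}$. So (2.4) gives (3.3).

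Now let $k$ be large. If $\|p_k\|_\infty<k^{-2}$, then $r_k<k^{-2}$ and we are done. Suppose that $\|p_k\|_\infty\ge k^{-2}$. Put $j=\lceil3\log_2k\rceil$, $m=\lfloor k/j\rfloor$ and $u=4\log k$. For $0\le i<j$ and $1\le l\le m$, double stochasticity gives
$$\mathbf P(v_{im,im+l}>u,\ S_k=y)\le\sum_zp_{im}(z)\sum_xe^{-u}P^{k-im-l}(x,y)=e^{-u}.$$
Applying the Markov property to the $j$ blocks of length $m$, we obtain
$$k^{-2}\le\|p_k\|_\infty\le\mathbf P(v_m^*\le u)^j+k^{-3}.$$
This forces $\mathbf P(v_m^*\le u)>1/2$. Lemma 6 then gives $H_m\le C\log k$. By Lemma 5 and (2.3),
$$m\theta_k\le\sum_{i=1}^m\theta_i\le Cf_m\le CH_m\le C\log k.$$
So $\theta_k\le C(\log k)^2/k$, and (3.3) finishes the proof. ∎

### 3.3 Gaps are paid for by contacts

Fix the horizon $n$. Define
$$d(k,l)=\max_{k\le j\le l}\max\{-\log Z_{k,j},\ v_{k,j}\}\ge0,\qquad D=\sum_{i=1}^Ld(k_{i-1},k_i).$$

**Lemma 11.** $Q[D]\le C(1+N_n)$.

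*Proof.* For $k<l$, let $G(k,l)$ be the part of $Z_{k,l}$ that comes from paths avoiding the spine strictly between times $k$ and $l$. Such a path sees only one tilted variable, at its endpoint. Hence
$$Q[G(0,l)\mid S]\le\chi\,p_l(S_l),\qquad Q[G(0,l)]\le\chi r_l.$$
For $0\le j\le l$, formula (2.2) and double stochasticity give
$$Q\Big[\frac{p_l(S_l)}{Z_j}\Big]=Q\Big[\frac{p_l(S_l)}{p_j(S_j)}\Big]=\sum_{x:\,p_j(x)>0}\ \sum_yP^{l-j}(x,y)\,p_l(y)\le1.\tag{3.4}$$

Given $S$, the environment variables are independent. The weight $G(0,l)$ is increasing in them and $1/Z_j$ is decreasing. Also
$$e^{d(0,l)}\le\sum_{j=0}^l\Big(\frac1{Z_j}+\frac1{p_j(S_j)}\Big).$$
Harris' inequality and (3.4) therefore give $Q[G(0,l)e^{d(0,l)}]\le\chi(2l+2)$. By Hölder's inequality and Lemma 10, for a small fixed $\gamma>0$,
$$\sum_{l\ge1}Q\big[G(0,l)e^{\gamma d(0,l)}\big]\le\chi\sum_{l\ge1}r_l^{1-\gamma}(2l+2)^\gamma\le C_2,$$
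where we take $C_2\ge1$.

Given $\mathcal F_n$, the probability of a specified contact set $\{k_0,\dots,k_L\}$ is
$$W_n^{-1}\,G'(k_L)\prod_{i=1}^LG(k_{i-1},k_i).$$
Here $G'(k)$ is the weight of the paths from $(k,S_k)$ that avoid the spine during $(k,n]$, so $Q[G'(k)\mid\mathcal F_k]\le1$. Summing over contact sets and using the Markov property, we obtain
$$Q\big[W_n\,e^{\gamma D}(2C_2)^{-L}\big]\le\sum_{L\ge0}2^{-L}=2.$$
Jensen's inequality gives $f_n+\gamma Q[D]-N_n\log(2C_2)\le\log2$. Since $f_n\ge0$, the lemma follows. ∎

## 4. The two main estimates

**Proposition A.** *If $f_n\ge C$, then $N_n\ge cf_n\log f_n$.*

*Proof.* Let $K$ be given by Lemma 9, for an $\varepsilon$ chosen in Step 1. For $u>K$ define $\sigma_1=0$ and
$$\rho_i=\inf\{k>\sigma_i:h_k\ge u\},\qquad \sigma_{i+1}=\inf\{k>\rho_i:h_k\le K\}.$$
Let $J_u=\#\{i:\sigma_i<n\}$, so that $J_u\ge1$.

**Step 1: there is $u_0$ such that $Q[J_u]\ge cf_n/u$ for all $u\ge u_0$.**

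Write $f_n=\sum_{k<n}Q[\log(W_{k+1}/W_k)]$. Call $k$ *inside* if $\sigma_i\le k<\rho_i$ for some $i$, and *outside* otherwise. This is determined by $\mathcal F_k$. An outside $k$ satisfies $k\ge1$ and $h_k>K$.

Given $\mathcal F_k$ and $S_{k+1}$, the mean of $W_{k+1}/W_k-1$ is $(\chi-1)(\mu_kP)(S_{k+1})$. Since $\log t\le t-1$, the outside terms contribute at most
$$(\chi-1)\sum_{k=1}^{n-1}Q\Big[\big\langle(\mu_k\mathbf 1_{\{\mu_k<e^{-K}\}})P,\ \mu_kP\big\rangle\Big]\le(\chi-1)\,\varepsilon\sum_{k=1}^{n-1}\theta_k\le\frac{f_n}4.$$
The first inequality uses Cauchy–Schwarz and Lemma 9. The second holds by Lemma 5 for a small fixed $\varepsilon$.

By Lemma 7, the inside terms contribute at most
$$Q\Big[\sum_{i:\,\sigma_i<n}(1+h_{\rho_i\wedge n})\Big].\tag{4.1}$$
To control the overshoot, note that
$$\Delta_k:=h_{k+1}-h_k\le\log(W_{k+1}/W_k)+v_{k,k+1}-\log\xi_{k+1,S_{k+1}}.$$
Given $\mathcal F_k$, the exponential of the first term has mean at most $\chi$, and that of the third has mean $1$. The second term has an exponential moment by (R). So $Q(\Delta_k>t\mid\mathcal F_k)\le Ce^{-c_1t}$ for some $c_1>0$.

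For $\sigma_i<n$, the times $k=(\rho_i\wedge n)-1$ are distinct and satisfy $h_k<u$. Hence (4.1) is at most
$$(1+u+2u/c_1)\,Q[J_u]+\sum_{k<n}Q\big[\mathbf 1_{\{h_k<u\}}(\Delta_k-2u/c_1)_+\big].$$
Since $Q(h_k<u)\le e^u\theta_k$, the last sum is at most $Ce^{-u}(1+f_n)$. For $u\ge u_0$ this is at most $(1+f_n)/4$. As $J_u\ge1$, Step 1 follows.

**Step 2: a fixed proportion of the $\sigma_i$ are contacts.**

Put
$$\pi_k=Q(S'_k=S_k\mid\mathcal F_n)=\frac{Z_k\,\|M_{k,n}(S_k,\cdot)\|_1}{W_n}.$$
Given $\mathcal F_k$, the environment in $(k,n]$ has density $\|M_{k,n}(S_k,\cdot)\|_1$ with respect to $\mathbb P$. So $Q[1/\pi_k\mid\mathcal F_k]=e^{h_k}$. By Jensen's inequality, $Q(S'_k=S_k\mid\mathcal F_k)\ge e^{-h_k}$.

Let $J'_u$ be the number of times $\sigma_i<n$ that are contacts. Since $h_{\sigma_i}\le K$,
$$Q[J_u']\ge e^{-K}Q[J_u]\ge cf_n/u\qquad(u\ge u_0).\tag{4.2}$$

**Step 3: a lower bound on the total depth.**

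Let $0=t_0<\dots<t_r$ be the contacts at which $h\le K$. They do not depend on $u$, and $r\le L$. Put $\hat h_j=\max_{t_{j-1}\le k\le t_j}h_k$.

Between any two of the times counted by $J'_u$, the process $h$ reaches $u$. Hence $\#\{j:\hat h_j\ge u\}\ge J'_u-1$. For $f_n\ge u_0$, integrating (4.2) gives
$$Q\Big[\sum_{j=1}^r\hat h_j\Big]\ge\int_{u_0}^{f_n}\Big(\frac{cf_n}u-1\Big)du\ge cf_n\log f_n-Cf_n.\tag{4.3}$$

**Step 4: an upper bound on the total depth.**

For $t_{j-1}\le k\le t_j$,
$$h_k\le K+(\Gamma_k-\Gamma_{t_{j-1}})+(X_k-X_{t_{j-1}})-\log(Z_k/Z_{t_{j-1}}).$$
By supermultiplicativity, $-\log(Z_k/Z_{t_{j-1}})$ is at most the sum of $d(k_{i-1},k_i)$ over the gaps contained in $[t_{j-1},t_j]$.

To handle $X$, let $\tau_0=0$ and $\tau_{i+1}=\inf\{k>\tau_i:|X_k-X_{\tau_i}|>1\}$. Each such move has size greater than $1$. So for all $t\le k$,
$$|X_k-X_t|\le2+\sum_{i:\,t<\tau_i\le k}(X_{\tau_i}-X_{\tau_{i-1}})^2.$$
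Summing over $j$ gives
$$\sum_{j=1}^r\hat h_j\le(K+2)L+\Gamma_n+\sum_{i\ge1:\,\tau_i\le n}(X_{\tau_i}-X_{\tau_{i-1}})^2+D.$$
The sum of squares has mean at most $Q[X_n^2]$. By Lemmas 5 and 11, the right-hand side has mean at most $C(1+N_n+f_n)$. Comparing with (4.3) proves the proposition. ∎

**Proposition B.** *For every $n$ there is $m$ with $H_m\le C(1+N_n)$ and $f_n\le2f_m+C$.*

*Proof.* Let $u=100(1+Q[D])$. By Lemma 11, $u\le C(1+N_n)$. By Markov's inequality and Lemma 10,
$$\mathbf P(v_l^*\le u)\le e^ur_l\le Ce^u/l.$$
So there is a least $m\ge1$ with $\mathbf P(v_m^*\le u)<1/100$, and it satisfies $\log m\le u+C$. Lemma 6, applied at $m-1$ if $m>1$, gives
$$H_m\le H_{m-1}+H_1\le Cu.$$

If $m\ge n$, then $f_n\le f_m$ and we are done. Suppose that $m<n$. If $k_L>m$, then subadditivity of $v$ gives $v_m^*\le D$. Therefore
$$Q(k_L>m)\le\mathbf P(v_m^*\le u)+Q(D>u)\le1/50.$$
So the event $E=\{Q(k_L>m\mid\mathcal F_n)>1/2\}$ has $Q(E)\le1/25$.

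Let $\widetilde W$ be the part of $W_n$ that comes from paths avoiding the spine during $(m,n]$. On $E^c$ we have $W_n\le2\widetilde W$. Also $Q[\widetilde W\mid S,\mathcal Y_m]\le W_m$. Hence
$$Q[\log(W_n/W_m);E^c]\le Q[2\widetilde W/W_m]\le2.$$
On $E$, Cauchy–Schwarz and Lemma 5 give
$$Q[\log(W_n/W_m);E]\le\tfrac15\big(\sqrt2\,f_n+C\sqrt{f_n}\big)\le\tfrac12f_n+C.$$
Adding the two bounds gives $f_n-f_m\le f_n/2+C$. ∎

**Corollary 12.** $\sup_nf_n(b_1)<\infty$.

*Proof.* By Lemma 4 and Proposition A, $\partial_\beta\log\log f_m\ge c$ on $[b_1,b_3]$ wherever $f_m\ge C$. Also $f_m$ is nondecreasing in $\beta$, and $f_m(b_3)\le H_m$ by (2.3). With $\kappa=e^{-c(b_3-b_2)}<1$, we obtain
$$f_m(\beta)\le C+H_m^\kappa\qquad\text{for all }m\text{ and all }\beta\in[b_1,b_2].$$
Proposition B and Lemma 4 now give, on $[b_1,b_2]$,
$$f_n\le C(1+N_n)^\kappa\le C(1+\partial_\beta f_n)^\kappa.$$
If $f_n(b_1)$ exceeds a suitable constant, it follows that $\partial_\beta f_n\ge cf_n^{1/\kappa}$ throughout $[b_1,b_2]$. Integrating gives
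$$f_n(b_1)^{-(1/\kappa-1)}\ge c\,(1/\kappa-1)(b_2-b_1).$$
This bounds $f_n(b_1)$ independently of $n$. ∎

## 5. Proof of Theorem 1

**Part 1.** Let $\beta<\beta_*$. Let $q>0$ be the probability that two independent walks from $o$ collide at some positive time. By transitivity, the collision times form a renewal process.

If $\chi(\beta)q<1$, then $\mathbb EW_n^2\le\sum_{j\ge0}(\chi q)^j<\infty$. So $f_n\le\log\mathbb EW_n^2$ is bounded.

Otherwise choose $\beta<b_1<b_2<b_3<\beta_*$. Then $\chi(b_1)q>1$. If $\tau$ is the first collision time, there is $z\in(0,1)$ with $\chi(b_1)\mathbf E^{\otimes2}z^\tau>1$. Consequently
$$\sum_{R\ge1}A_R(b_1)z^R=\sum_{j\ge1}\big(\chi(b_1)\mathbf E^{\otimes2}z^\tau\big)^j=\infty.$$
So $A_R(b_1)$ is unbounded and (3.1) holds. Corollary 12 and Lemma 4 give $\sup_nf_n(\beta)<\infty$.

In both cases $(W_n)$ is uniformly integrable, so $\mathbb EW_\infty=1$. Let $W_\infty^{n,x}$ be the limiting partition function started from $(n,x)$. Fatou's lemma gives $W_\infty\ge\sum_xW_n(x)W_\infty^{n,x}$. Both sides have mean one, so equality holds almost surely.

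Since $W_n(x)>0$ exactly when $p_n(x)>0$, the event $\{W_\infty>0\}$ is independent of every $\mathcal Y_n$. It therefore has probability one. Finally, $n^{-1}\log W_n\to0$ almost surely, and (2.1) gives $F(\beta)=0$.

**Part 2.** This is the block fractional moment argument of Comets and Vargas [6]. If $\beta>\beta_*$, Lemma 4 gives an $n$ with $a_n(\beta)>0$. Put $\phi(t)=\sum_x\mathbb E[W_n(x)^t]$. For $t\in[s,1]$,
$$\phi(t)\le\sum_xp_n(x)^t\le\Big(\sum_yP(o,y)^t\Big)^n<\infty.$$
We have $\phi(1)=1$. Monotone convergence of difference quotients gives $\phi'(1-)=a_n>0$. So $\phi(t)<1$ for some $t\in(s,1)$.

Decompose paths according to their positions at multiples of $n$, and use $(\sum w_i)^t\le\sum w_i^t$. This gives $\mathbb E[W_k^t]\le\phi(t)^{\lfloor k/n\rfloor}$. Jensen's inequality gives $F(\beta)<0$. Markov's inequality and Borel–Cantelli give almost sure exponential decay. ∎

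## 6. Proof of Theorem 2

As in [16], we use a long jump of low cost. Here its role is to spread out the starting mass.

Fix $\beta>0$ and $\varepsilon\in(0,1/2)$. Let $B_t=\{y:P(o,y)\le t\}$. There are arbitrarily small $t$ with $P(o,B_t)\ge t^\varepsilon$. Otherwise
$$\sum_yP(o,y)^{1-\varepsilon/2}\le\sum_{j\ge0}2^{(j+1)\varepsilon/2}P(o,B_{2^{-j}})<\infty,$$
and (R) would hold.

For such a $t$, let $n=\lfloor\log(1/t)/(4\log\chi)\rfloor$. Let $W'$ be the length-$n$ partition function of the walk conditioned on $S_1\in B_t$. Then $W_n\ge t^\varepsilon W'$.

The conditioned law of $S_1$ has atoms of size at most $t^{1-\varepsilon}\le\sqrt t$. By double stochasticity, the same holds at all later times. Two independent conditioned walks therefore collide in $[1,n]$ with probability at most $n\sqrt t$. So
$$\operatorname{Var}W'\le\chi^nn\sqrt t\le nt^{1/4}\longrightarrow0\qquad(t\to0).$$
By (2.1), Cauchy–Schwarz and Chebyshev's inequality,
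$$\mathbb E\log W'\ge-\log2-Cn\,\mathbb P(W'<1/2)^{1/2}=-o(n).$$
Letting $t\to0$ gives $F(\beta)\ge-4\varepsilon\log\chi$. Now let $\varepsilon\to0$. ∎

## 7. Proof of Proposition 3

Orient the $(r+1)$-regular tree towards a fixed end, so that each vertex has one parent and $r$ children. The walk moves to the parent with probability $1/2$ and to each child with probability $1/(2r)$. This kernel is transitive, but it is not doubly stochastic for $r\ge2$. The construction of $Q$ in Section 2.1 still applies.

The height $I_k$ of the walk, which increases on steps to the parent, is a simple random walk on $\mathbb Z$. Let $T_j$ be its hitting time of $j$. Put $q_k=\mathbf P(T_1=k)$. Since $q_k=O(k^{-3/2})$, the entropy $\mathcal H=-\sum_kq_k\log q_k$ is finite. It does not depend on $r$. Take $\omega$ standard Gaussian, so that $\chi=e^{\beta^2}$.

**If $\beta^2/2>\mathcal H$, then $W_\infty=0$ for every $r$.** Let $w_k=\mathbf E[\prod_{i\le k}\xi_{i,S_i};\,T_1=k]$. Then $Z_{T_1}\ge w_{T_1}$. All paths contributing to $w_k$ share their last site. Conditioning on the weight at that site and using Jensen's inequality gives
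$$Q[\log Z_{T_1}]\ge\sum_k\mathbb E[w_k\log w_k]\ge\mathbb E[\xi\log\xi]-\mathcal H=\beta^2/2-\mathcal H>0.$$
The negative part of $\log w_{T_1}$ is integrable, because $Q[q_{T_1}/w_{T_1}]=1$ and $\mathcal H<\infty$.

By the law of large numbers, $W_{T_j}\ge\prod_{i\le j}Z_{T_{i-1},T_i}\to\infty$ almost surely under $Q$. The Lebesgue decomposition of $Q$ with respect to $\mathbb P$ then gives $\mathbb EW_\infty=Q(\limsup_nW_n<\infty)=0$.

**For any fixed $\beta$, we have $F(\beta)=0$ if $r$ is large.** Take two walks that share the height process $I$ and are conditionally independent given $I$. Let $\ell_n$ count their collisions in $[1,n]$. Let $W_n^I$ be the partition function conditioned on $I$. Convexity and Jensen's inequality give
$$f_n\le\mathbf E\,\mathbb E[W_n^I\log W_n^I]\le\mathbf E\log\mathbb E[(W_n^I)^2]=\mathbf E\log\mathbf E[\chi^{\ell_n}\mid I].$$

Put $Y=\mathbf E[\chi^{\ell_{T_1}}\mid I]$. Decomposing $I$ into its downward excursions from $0$ before $T_1$ gives
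$$Y=\chi\prod_{i=1}^{J}\chi\Big(1-\frac1r+\frac{Y_i}r\Big).$$
Here $\mathbf P(J=j)=2^{-j-1}$ for $j\ge0$, and the $Y_i$ are independent copies of $Y$, independent of $J$.

Choose $t\in(0,1]$ with $\chi^t\le1.1$, and then $r$ with $r^{-t}\le1/20$. The recursion preserves the bound $\mathbf EY^t\le2$, since
$$\frac{\chi^t}{2-\chi^t(1+2r^{-t})}\le\frac{1.1}{2-1.21}<2.$$
Truncate the recursion at a finite depth, with value $1$ there. The excursions have finite depth almost surely, so Fatou's lemma gives $\mathbf EY^t\le2$. In particular $\mathbf E\log Y<\infty$.

The two walks coincide at every $T_j$. Wald's identity therefore gives
$$f_n\le\mathbf E\big[1+\max_{k\le n}I_k\big]\,\mathbf E\log Y=O(\sqrt n).$$
We have $Q(W_n\le1/4)\le1/4$ and $Q[(\log W_n)_+]\le f_n+1$. Hence $Q(1/4<W_n\le e^{4(f_n+1)})\ge1/2$, and so
$$\mathbb P(W_n>1/4)\ge\tfrac12e^{-4(f_n+1)}=e^{-O(\sqrt n)}.$$
On the other hand, $\log W_n$ is a $\beta\sqrt n$-Lipschitz function of $\omega$. If $F(\beta)<0$, Gaussian concentration would make this probability exponentially small in $n$. So $F(\beta)=0$.

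Now fix $\beta>\sqrt{2\mathcal H}$ and take $r$ large. Then $\beta_c\le\sqrt{2\mathcal H}<\beta\le\bar\beta_c$. ∎
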